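\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\Dom}{\mathcal D}
\newcommand{\tT}{\widetilde T}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\smallskip\noindent$\rhd$ \emph{#1}}

\begin{document}
\title{\textbf{Critical couplings for the two-electron\\ Dirac-Coulomb operator and Hardy inequalities}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Dirac-Coulomb Hamiltonian of two electrons and a point nucleus is essentially self-adjoint if the nuclear coupling satisfies $|\nu|\le\sqrt3/2$ and the electron-electron coupling satisfies $|\kappa|<\sqrt3$. Both thresholds are optimal. With the physical fine structure constant, this covers all helium-like ions with $Z\le118$. The proof is not perturbative. It rests on a Hardy inequality at the triple collision, which follows from a rigidity theorem for homogeneous solutions near the collision of the two electrons.
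\end{abstract}

\section{Introduction and main results}

Relativistic computations on atoms and molecules start from the \emph{Dirac-Coulomb Hamiltonian}, the sum of one Dirac operator per electron and of all Coulomb potentials. Its non-relativistic counterpart has a unique self-adjoint realization, by a theorem of Kato~\cite{Kato}. For one Dirac electron, self-adjointness is governed by \emph{Hardy inequalities}, which determine the critical charge~\cite{EL} and, in an Aharonov-Bohm field, the critical flux~\cite{DEL}. For two electrons, kinetic energies of opposite signs can cancel. The operator is then not elliptic, and the interaction is not relatively bounded. Whether it is essentially self-adjoint is one of the open problems put forward by Derezi\'nski~\cite{Der}. We answer this question and find the two \emph{critical couplings}. Each of them is fixed by a collision of two particles, and the collision of all three imposes no further condition.

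\medskip Let $X_1,X_2\in\R^3$ be the positions of the electrons. In units where $m=\hbar=c=1$, we consider
\[
H_{\nu,\kappa}:=\sum_{k=1}^2\Big(-i\,\boldsymbol\alpha^{(k)}\cdot\nabla_{X_k}+\beta^{(k)}-\frac\nu{|X_k|}\Big)+\frac\kappa{|X_1-X_2|}\quad\mbox{on}\quad C_c^\infty(\R^6,\C^4\otimes\C^4)\,,
\]
where $\boldsymbol\alpha^{(k)}$ and $\beta^{(k)}$ are the Dirac matrices acting on the $k$-th factor.

\begin{thm}[Self-adjointness of the two-electron operator]\label{Thm:main}
If $|\nu|\le\sqrt3/2$ and $|\kappa|<\sqrt3$, then $H_{\nu,\kappa}$ is essentially self-adjoint. If $|\nu|>\sqrt3/2$ or $|\kappa|>\sqrt3$, it is not.
\end{thm}

The physical values are $\kappa\approx1/137.036$ and $\nu=Z\kappa$, so the first statement applies to $Z\le118$. It passes to antisymmetric functions, as $H_{\nu,\kappa}$ commutes with the exchange of the electrons. Since $C_c^\infty$ is a core, models with extended charges converge to $H_{\nu,\kappa}$ in the strong resolvent sense whenever their potentials converge in $L^2_{\rm loc}$. We do not decide the case $|\kappa|=\sqrt3$, and we do not treat three or more electrons.

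\begin{cor}[Molecules and external fields]\label{Cor:mol}
Let $|\kappa|<\sqrt3$. The operator remains essentially self-adjoint if the nucleus is replaced by finitely many point nuclei at distinct positions, each with coupling in $[-\sqrt3/2,\sqrt3/2]$, and if a locally bounded Hermitian matrix potential on $\R^6$ is added.
\end{cor}

To state the two results behind Theorem~\ref{Thm:main}, we drop the mass terms, which are bounded. As $\boldsymbol\alpha$ is equivalent to $\boldsymbol\sigma\oplus(-\boldsymbol\sigma)$, where $\boldsymbol\sigma$ denotes the Pauli matrices, the operator then splits into four blocks on $L^2(\R^6,\C^2\otimes\C^2)$. Let
\[
x=\tfrac12(X_1-X_2)\,,\quad y=\tfrac12(X_1+X_2)\,,\quad p=-i\nabla_x\,,\quad P=-i\nabla_y\,,\quad r=|x|\,,\quad\rho^2=|x|^2+|y|^2\,.
\]
Up to the reflection $(x,y)\mapsto-(x,y)$, each block is
\[
H=T+W+V\,,\quad T=\ba\cdot p+\bb\cdot P\,,\quad W=\frac gr\,,\quad V=-\frac\nu{|y+x|}-\frac\nu{|y-x|}\,,\quad g=\frac\kappa2\,,
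\]
with $\ba=\frac12(\boldsymbol\sigma^{(1)}\mp\boldsymbol\sigma^{(2)})$ and $\bb=\frac12(\boldsymbol\sigma^{(1)}\pm\boldsymbol\sigma^{(2)})$. We call the upper signs \emph{Case~I} and the lower signs \emph{Case~II}. With $\tT=\bb\cdot p+\ba\cdot P$, we have
\begin{equation}\label{alg}
\tT\,T=p\cdot P\,,\qquad T^2+\tT^2=p\cdot p+P\cdot P\,.
\end{equation}
The operator $H$ is homogeneous and commutes with the joint rotations of $x$, $y$ and the spins.

\begin{thm}[Rigidity at the collision of the electrons]\label{Thm:rigid}
Let $\nu\in\R$ and $0<|\kappa|<\sqrt3$. Let $\psi$ be a smooth solution of $H\psi=0$ in $\{0<|x|<R\,|y|\}$, with fixed total angular momentum, and homogeneous of degree $d\in\C$ with $\Re d\le-1/2$. If $|\psi|+r\,|\nabla_x\psi|\le C\,r^{-3/2}$ for $|y|=1$, then $\psi$ vanishes for small $|x|/|y|$.
\end{thm}

This statement is local, as nothing is prescribed at $|x|=R\,|y|$. What makes it possible is the smoothness across the cone
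\[
\mathcal K:=\{x\cdot y=0\}=\{|X_1|=|X_2|\}\,.
\]
A singularity on $\mathcal K$ describes a pair of opposite energies travelling to or from infinity, as in the argument of Brown and Ravenhall~\cite{BR}. Theorem~\ref{Thm:rigid} says that a self-similar solution cannot avoid such radiation. Let $\Sp=\{\rho=1\}$.

\begin{prop}[Hardy inequality at the triple collision]\label{Prop:Hardy}
Let $|\nu|\le\sqrt3/2$ and $0<|\kappa|<\sqrt3$. Fix the total angular momentum and a compact set $K\subset\{\Re z\ge0\}$. There is a constant $C$ such that
\[
\Re z\;\|\psi\|_{L^2(\Sp)}\le C\,\|H\psi\|_{L^2(\Sp)}
\]
whenever $\psi$ is homogeneous of degree $-\frac52-z$ with $z\in K$ and both norms are finite.
\end{prop}

With $\sigma=\Re z$, this is the Mellin transform of the inequality $\sigma\,\|\rho^{\sigma-1/2}\psi\|\le C\,\|\rho^{\sigma+1/2}H\psi\|$. We do not know whether $C$ is uniform in $\Im z$ and in the angular momentum, and we shall not need this.

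\medskip Our strategy for Theorem~\ref{Thm:rigid} is to continue $\psi$ in $r$ to the Riemann surface of the logarithm. We show that it grows at most like $|r|^{-3/2}$ on every sheet. This almost forces its Frobenius series at $x=0$ to converge, whereas an explicit recursion shows that they diverge. A positive commutator gives Proposition~\ref{Prop:Hardy} up to a compact error, which Theorem~\ref{Thm:rigid} removes. A shift of contour in $z$ then proves that no probability flows through the origin.

\medskip Let us review earlier work. The one-electron operator is essentially self-adjoint on $C_c^\infty(\R^3\setminus\{0\})$ if and only if $|\nu|\le\sqrt3/2$, and the domain of its closure then lies in $H^{1/2}$: see~\cite{Thaller,Nenciu}. We use both facts. For two electrons, essential self-adjointness was stated by Okaji, Kalf and Yamada~\cite{OKY}, but Deckert and Oelker~\cite{DO} found a gap in the proof. They constructed a distinguished extension for a \emph{bounded} external potential and $|\kappa|<2/\pi$. To our knowledge, this is the best result in the literature.

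Several of our tools are classical. The Mellin transform at a conical point goes back to Kondrat'ev~\cite{Kon}. The commutator estimate is of the kind introduced by Mourre~\cite{Mourre} and, at radial points, by Melrose~\cite{Mel}; see also~\cite{Vasy}. Continuing solutions of elliptic equations by means of wave equations is the method of Lewy~\cite{Lewy} and Vekua~\cite{Vekua}. Lemma~\ref{Lem:exp} is a variant of Zerner's principle~\cite{Zerner}. Step~2 of Lemma~\ref{Lem:ind} excludes waves concentrated on an unstable classical orbit, a phenomenon studied by other means in~\cite{HS}. In spirit, Theorem~\ref{Thm:rigid} is close to the theorem that corners always scatter~\cite{BPS}.

\medskip Section~\ref{Sec:two} treats collisions of two particles. Theorem~\ref{Thm:rigid} is proved in Section~\ref{Sec:rigid} and Proposition~\ref{Prop:Hardy} in Section~\ref{Sec:Hardy}. Section~\ref{Sec:sa} contains the proofs of Theorem~\ref{Thm:main} and Corollary~\ref{Cor:mol}. Unless stated otherwise, $0<|g|<\sqrt3/2$. Scalar products are antilinear in the first variable.

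\section{Collisions of two particles}\label{Sec:two}

Identify $\C^2\otimes\C^2$ with the matrices $-i\phi+E\cdot\boldsymbol\sigma$, where $(\phi,E)\in\C\oplus\C^3$. Then $\boldsymbol\sigma^{(1)}$ is multiplication by $\boldsymbol\sigma$ on the left and $\boldsymbol\sigma^{(2)}$ is multiplication by $-\boldsymbol\sigma$ on the right. In Case~I,
\[
\ba\cdot p\,(\phi,E)=(\operatorname{div}_xE,\,-\nabla_x\phi)\,,\qquad\bb\cdot P\,(\phi,E)=(0,\,\operatorname{curl}_yE)\,,
\]
and in Case~II,
\[
\ba\cdot p\,(\phi,E)=(0,\,\operatorname{curl}_xE)\,,\qquad\bb\cdot P\,(\phi,E)=(\operatorname{div}_yE,\,-\nabla_y\phi)\,.
\]
Define $D(\zeta)$ on $L^2(S^2,\C^4)$ by $r\,(\ba\cdot p+W)\,r^\zeta v=r^\zeta D(\zeta)\,v$. It commutes with the rotations of $x$ and the spins. We call the corresponding quantum number $j\ge0$ the \emph{relative angular momentum}, and $D_j(\zeta)$ the corresponding block.

Let $Y$ be a spherical harmonic of degree $j$ and $l=\sqrt{j(j+1)}$. Use the scalar $Y$ and the vector fields $Y\hat x$, $l^{-1}\nabla_{S^2}Y$, $l^{-1}\hat x\wedge\nabla_{S^2}Y$ as a basis, omitting the last two if $j=0$. In the two cases, $D_j(\zeta)$ is respectively
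\[
\begin{pmatrix}g&\zeta+2&-l&0\\-\zeta&g&0&0\\-l&0&g&0\\0&0&0&g\end{pmatrix}\quad\mbox{and}\quad\begin{pmatrix}g&0&0&0\\0&g&0&-l\\0&0&g&-\zeta-1\\0&-l&\zeta+1&g\end{pmatrix}\,.
\]
In Case~II we have $D_0=g$. In all other cases, Cramer's rule gives
\begin{equation}\label{Dinv}
\|D_j(\zeta)^{-1}\|\le\frac{C\,(1+j+|\zeta|)^2}{|(\zeta+1)^2-\gamma_j^2|}\,,\qquad\gamma_j:=\begin{cases}\sqrt{j(j+1)+1-g^2}&\mbox{in Case I, }j\ge0\,,\\\sqrt{j(j+1)-g^2}&\mbox{in Case II, }j\ge1\,.\end{cases}
\end{equation}
We have $\gamma_j>1/2$, so $D(\zeta)^{-1}$ is holomorphic and bounded near the strip $-\frac32\le\Re\zeta\le-\frac12$. Moreover,
\begin{equation}\label{qj}
q_j:=\gamma_j-1-j\in(-1,0)\quad\mbox{is strictly monotone in $j$ and tends to }-\tfrac12\,.
\end{equation}
The domain of $H^*$ is the set of $\psi\in L^2$ with $H\psi\in L^2$ in the sense of distributions.

\begin{lem}\label{Lem:local}
Let $|\nu|\le\sqrt3/2$. If $\psi$ is in the domain of $H^*$ and vanishes near the origin, then it is a limit in graph norm of functions of $C_c^\infty$ that vanish near the planes $x=0$, $X_1=0$ and $X_2=0$.
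\end{lem}
\begin{proof}
Multiplication by a smooth cutoff is continuous for the graph norm, and cutoffs at infinity converge in that norm. We may therefore assume that $\psi$ is supported in a small ball meeting at most one of the planes, and discard the bounded potentials. If the ball meets no plane, we mollify. Near $X_1=0$ we mollify in $X_2$ and use the one-electron result, and likewise near $X_2=0$.

Near $x=0$ we mollify in $y$, after which $f=(\ba\cdot p+W)\psi\in L^2$. The Mellin transform $\hat\psi(\zeta)=\int_0^\infty r^{-\zeta-1}\psi\,dr$ satisfies $D(\zeta)\hat\psi=\widehat{rf}$. It therefore continues from $\Re\zeta<-\frac32$ to $\Re\zeta<-\frac12$, and Plancherel's theorem gives the Hardy inequality
\[
\|\psi/r\|\le C\,\|(\ba\cdot p+W)\,\psi\|\,.
\]
This allows us to cut off near $x=0$ and then to mollify.
\end{proof}

\section{Homogeneous solutions}\label{Sec:rigid}

In this section we prove Theorem~\ref{Thm:rigid}. We may take $R$ small. Collect an orthonormal basis of the span of the rotations of $\psi$ into one function with values in $\C^4\otimes\C^N$, still denoted by $\psi$, and let $u(x)=\psi(x,e_3)$. Let $\mathbf j$ be the generator of the rotations of $x$ and the spins, which is $x\wedge\nabla_x$ plus constant matrices. Homogeneity and rotation covariance give, at $y=e_3$,
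\begin{equation}\label{P}
\nabla_y\psi=e_3\,(d-x\cdot\nabla_x)\,u-e_3\wedge(\mathbf M-\mathbf j)\,u\,,
\end{equation}
where $\mathbf M$ is a triple of constant matrices on $\C^N$. Thus $P$ becomes a first order operator in $x$ with affine coefficients, and $p\cdot P$ becomes $x_3\Delta$ plus a first order operator with constant coefficients. The equations $H\psi=0$ and $\tT H\psi=0$ read
\begin{equation}\label{sys}
\ba\cdot p\,u+(W+V+\bb\cdot P)\,u=0\,,\qquad x_3\,\Delta u+W\,\bb\cdot p\,u=O(1)\,\nabla u+O(r^{-2})\,u\,.
\end{equation}
As $u$ is covariant under rotations about $e_3$, it is determined by its values at
\[
x=r\,(\cos\varphi,0,\sin\varphi)\,,\qquad r=e^\tau\,,\qquad\varphi\in\R/2\pi\Z\,,
\]
and the azimuthal derivative acts on it as a constant matrix. So~\eqref{sys} is a system in $(\tau,\varphi)$. Its coefficients are $2\pi i$-periodic in $\tau$, and holomorphic for $\sin2\varphi\ne0$ in
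\[
\Omega_R:=\big\{(\tau,\varphi)\in\C\times\C/2\pi\Z\,:\,|r|\,e^{|\Im\varphi|}<R\big\}\,.
\]
We write $\theta=\Im\tau$ and $\epsilon=\Im\varphi$. For bounded $\epsilon$, the second equation has the form
\begin{equation}\label{ell}
(\partial_\tau^2+\partial_\varphi^2)\,u=\mathcal Ru\,,\qquad|\mathcal Ru|\le\frac C{|r|}\Big(\frac{|\nabla_{\tau,\varphi}u|}{|\sin2\varphi|}+\frac{|u|}{|\sin2\varphi|^2}\Big)\,.
\end{equation}
Let $\mathcal X_R$ be the space of smooth functions of the real variables $\tau<\log R$ and $\varphi$ which solve~\eqref{sys} for $\sin2\varphi\neq0$ and have finite norm $\|u\|_{\mathcal X_R}:=\sup r^{3/2}\,(|u|+|\nabla_{\tau,\varphi}u|)$.

\subsection{Analytic continuation}

\begin{lem}\label{Lem:ext}
Every $u\in\mathcal X_R$ extends holomorphically to $\Omega_R$. For $R'<R$ and bounded $\epsilon$,
\[
|u|\le\|u\|_{\mathcal X_R}\,\exp\big(C\,(1+|\theta|)/|r|\big)\quad\mbox{in }\Omega_{R'}\,.
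\]
In particular, $\mathcal X_R$ is a Banach space.
\end{lem}
\begin{proof}
Let $(t,s)$ stand for $(\varphi-\varphi_0,\tau)$ or for $(\tau-\tau_0,\varphi)$, and let $u_\pm=(\partial_t\pm i\partial_s)u$. The Cauchy problem for~\eqref{ell} with data at $t=0$ is the Volterra system
\begin{equation}\label{Volt}
\begin{aligned}
u_\pm(t,s)&=u_\pm(0,s\pm it)+\int_0^t(\mathcal Ru)\big(t',s\pm i(t-t')\big)\,dt'\,,\\
u(t,s)&=u(0,s)+\frac12\int_0^t(u_++u_-)(t',s)\,dt'\,.
\end{aligned}
\end{equation}
For imaginary $t$, only real shifts of $s$ occur. Picard's iteration converges as long as the poles of $\mathcal R$ are avoided, and holomorphic data give a holomorphic solution in a neighbourhood.

\step{Continuation in $\varphi$.} Let $\tau$ and $\varphi_0$ be real, with $\sin2\varphi_0\ne0$. There $u$ is real analytic by ellipticity, and~\eqref{Volt} continues it to $\varphi=\varphi_0+i\epsilon$. Gronwall's lemma, applied to $|u_+|+|u_-|+|u|/|\sin2\varphi|$, gives
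\begin{equation}\label{loglog}
\log\frac{|u|+|u_+|+|u_-|}{\|u\|_{\mathcal X_R}}\le\frac Cr\,\log\frac2{|\sin2\varphi_0|}\,.
\end{equation}
We claim that $u$ and $u_\pm$ are continuous across the lines $\sin2\varphi_0=0$. Let $u^\sharp$ be the Taylor polynomial of order $n$ of $u$ in $\varphi$ at $\varphi_0$, evaluated at $\varphi_0+i\epsilon$. It is smooth in $\varphi_0\in\R$. Since $|\sin2\varphi|\ge|\epsilon|$, it solves~\eqref{ell} up to $O(|\epsilon|^{n-3})$. The difference $v=u-u^\sharp$ solves~\eqref{Volt} with zero data and this source. Keep $\tau$ in a compact set and take $n$ large. The iteration is then a contraction for the norm $\sup|\epsilon|^{2-n}\,(|v_+|+|v_-|+|v/\epsilon|)$, uniformly in $\varphi_0\in\R$. This proves the claim.

By Morera's theorem, $u$ and $u_\pm$ are holomorphic in $\varphi$ for real $\tau$. The left side of~\eqref{loglog} is subharmonic in $\varphi$, and the right side is integrable. By the mean value inequality, the left side is at most $C/r$.

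\step{Continuation in $\tau$.} Now solve~\eqref{Volt} from a real $\tau_0$ to $\tau_0+i\theta$, on a circle $\epsilon={\rm const}\ne0$. No pole is met. We obtain holomorphic extensions to $\Omega_R\cap\{\epsilon>0\}$ and to $\Omega_R\cap\{\epsilon<0\}$, with the stated bound away from $\epsilon=0$. Their Fourier coefficients in $\varphi$ are holomorphic in $\tau$ and agree for real $\tau$, hence for all $\tau$. The common Fourier series converges in $\Omega_R$. The maximum principle in $\varphi$ gives the bound near $\epsilon=0$.
\end{proof}

\subsection{Growth on the other sheets}

Our next aim is to replace the exponential bound by a polynomial one. For $\xi\in\C^2$, we write $\xi^2=\xi_1^2+\xi_2^2$.

\begin{lem}\label{Lem:exp}
Let $u\in\mathcal X_R$ and $\mathsf z_n=(\tau_n,\varphi_n)$, with $r_n\to0$ and $\varphi_n\to\varphi$. Let $\Lambda_n\to+\infty$ with $r_n\Lambda_n\to m\in\C$. Assume that $u(\mathsf z_n)\neq0$ and that
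\[
|u(\mathsf z_n+\eta/\Lambda_n)|\le e^{\Re(\xi\cdot\eta)+o(1)}\,|u(\mathsf z_n)|
\]
locally uniformly in $\eta\in\C^2$. Then $\xi^2\,(m^2\,\xi^2\sin^2\varphi+g^2)=0$.
\end{lem}
\begin{proof}
By the theorems of Montel and Liouville, a subsequence of $u(\mathsf z_n+\eta/\Lambda_n)/|u(\mathsf z_n)|$ converges to $e^{\xi\cdot\eta}\,v$ with $|v|=1$. Multiply the two equations~\eqref{sys} by $r/\Lambda_n$ and $r^2/\Lambda_n$. In the limit,
\[
\ba\cdot k\,v=0\,,\qquad(m\,\xi^2\sin\varphi+g\,\bb\cdot k)\,v=0\,,
\]
where $k=-i\,(\xi_1\hat x+\xi_2\,\partial_\varphi\hat x)$. If $\Lambda_n\cos\varphi_n$ stays bounded, the azimuthal terms leave negative powers of $\eta_2+{\rm const}$, which we remove by letting $\eta_2\to\infty$. The conclusion follows from $(\ba\cdot k)^2+(\bb\cdot k)^2=k\cdot k=-\xi^2$, see~\eqref{alg}.
\end{proof}

Define the \emph{indicator} of $u$ on $\C\times\C/2\pi\Z$ by
\[
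h(\tau,\varphi):=\limsup_{\varepsilon\to0_+,\;(\tau',\varphi')\to(\tau,\varphi)}\varepsilon\,\log^+|u(\tau'+\log\varepsilon,\varphi')|\,.
\]
It is nonnegative, plurisubharmonic, and locally bounded by Lemma~\ref{Lem:ext}. It satisfies $h(\tau+t,\varphi)=e^{-t}h(\tau,\varphi)$ for real $t$.

We shall often use the two-constants theorem in the following form. A bounded plurisubharmonic function which is nonpositive on $\R^2$, or on $\C\times\R$, is locally at most a constant times the distance to that set. Applied to the functions in the definition of $h$, it shows that $h=0$ for real $(\tau,\varphi)$.

Suppose that $\Phi$ is $C^2$ and that $h-\Phi$ has a local maximum at a point where $h>0$. Then, with $\xi=2\,\partial\Phi$ at that point,
\begin{equation}\label{eik}
\xi^2\,\big(e^{2\tau}\,\xi^2\sin^2\varphi+g^2\big)=0\,.
\end{equation}
Indeed, we can make the maximum strict by adding a quartic term to $\Phi$. It is then a limit of local maxima of $\varepsilon_n\log|u(\cdot+\log\varepsilon_n,\cdot)|-\Phi$, and Lemma~\ref{Lem:exp} applies with $\Lambda_n=1/\varepsilon_n$.

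\begin{lem}\label{Lem:ind}
The indicator vanishes in a neighbourhood of $\{\epsilon=0\}$.
\end{lem}
\begin{proof}
Let $\bar h(\theta,\epsilon)=\max_{\varphi_0\in\R}h(i\theta,\varphi_0+i\epsilon)$. This function is convex in $\epsilon$ and satisfies $\partial_\theta^2\bar h+\bar h\ge0$. Hence its Lipschitz constant on a disc of radius $\delta\le1$ is at most $C/\delta$ times its supremum on the double disc. In particular it is continuous, and $\bar h(0,0)=0$. It suffices to prove that $\bar h(\theta_0,0)=0$ implies $\bar h=0$ near $(\theta_0,0)$. Let $s$ be the distance from $(\theta,\epsilon)$ to $(\theta_0,0)$.

\step{Step 1: this holds if $\theta_0\notin\pi\Z$, or if $\bar h=o(s)$.} Otherwise, for every small $\delta$, the function $(\delta-s)\,\bar h$ has a positive maximum $\mu_0$ at a point with $0<s<\delta$. Let $\mu=\mu_0/(\delta-s)$, and apply~\eqref{eik} to $\Phi=e^{-\Re\tau}\mu$ at $\Re\tau=0$. As $\mu\le\delta\,|\nabla\mu|$,
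\[
\xi=(-\mu-i\,\partial_\theta\mu,\,-i\,\partial_\epsilon\mu)\,,\qquad\xi^2=-|\nabla\mu|^2\,(1+O(\delta))\ne0\,.
\]
Therefore $e^{2i\theta}\,|\nabla\mu|^2\sin^2\varphi=g^2\,(1+O(\delta))$. Here $|\nabla\mu|$ is at most the Lipschitz constant of $\bar h$, and $\Im\varphi=O(\delta)$. Letting $\delta\to0$, we find that $e^{2i\theta_0}=1$ and that the Lipschitz constant does not tend to zero. This is a contradiction.

\smallskip It remains to prove that $\bar h=o(s)$ when $\theta_0\in\pi\Z$. We use the coordinates $w=e^{-\tau}(\cos\varphi,\sin\varphi)$. They identify $\{|\theta-\theta_0|<\pi/2\}$ with $\{w\in\C^2:w^2\notin(-\infty,0]\}$. The function $h$ is positively homogeneous of degree one in $w$ and vanishes for real $w$. With $\xi=2\,\partial_w\Phi$, equation~\eqref{eik} becomes
\begin{equation}\label{eikw}
\xi^2\,\big(w_2^2\,\xi^2+g^2\,w^2\big)=0\,.
\end{equation}

We need a version of this on the hypersurface $\Sigma=\{\Im w_2=0\}$. Suppose that $h\le\Phi$ on $\Sigma$ near $w^0$ and that $h(w^0)=\Phi(w^0)>0$. Extend $\Phi$ independently of $\Im w_2$. Then $h-\Phi\le C\,|\Im w_2|$, because $h-\Phi+C\,(\Im w_2)^2$ is subharmonic in $w_2$. At a maximum of $h-\Phi-|w-w^0|^4-n\,(\Im w_2)^2$ we thus have $n\,|\Im w_2|\le C$. Letting $n\to\infty$, we obtain~\eqref{eikw} at $w^0$, with $\xi=2\,\partial_w\Phi-(0,it_2)$ for some real $t_2$.

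\step{Step 2: $h=0$ on $\Sigma$ near the real plane.} For $0\le\beta<\pi/2$, let
\[
M(\beta)=\max\big\{h(e^{i\beta}s_1,s_2)\,:\,(s_1,s_2)\in\R^2\,,\;s_1^2+s_2^2=1\big\}\,.
\]
Suppose that $M\not\equiv0$ and let $\beta_0=\inf\{M>0\}$. We have $M(\beta_0)=0$. This is known if $\beta_0=0$. If $\beta_0>0$, it holds because $h$ is subharmonic in $w_1$ and a half-disc is not thin at its boundary. By the two-constants theorem, $M(\beta)\le C\,(\beta-\beta_0)$. For small $\delta$, there is therefore a function
\[
\mu(\beta)=\mu_0\,\frac{(\beta-\beta_0)^{3/4}}{\beta_0+\delta-\beta}\,,\qquad\mu_0>0\,,
\]
which touches $M$ from above at some $\beta\in(\beta_0,\beta_0+\delta)$. At this point,
\begin{equation}\label{slope}
0<\mu\le C\,\delta\,,\qquad\mu'\ge\frac{3\,\mu}{4\,(\beta-\beta_0)}\,.
\end{equation}
The maximum defining $M(\beta)$ is attained with $s_1\ne0$, since $h(0,s_2)=0$. Taking $\Phi=\mu(\beta)\,(s_1^2+s_2^2)^{1/2}$, we obtain~\eqref{eikw} with
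\[
\xi_1=e^{-i\beta}\,(\mu\,s_1-i\,t_1)\,,\qquad\xi_2=\mu\,s_2-i\,t_2\,,\qquad t_1=\mu'/s_1\,.
\]
If $\xi^2=0$, the real part of $\xi_2=\pm i\,\xi_1$ gives $\mu'\le|t_1|\le2\mu/\cos\beta$. For small $\delta$ this contradicts~\eqref{slope}. So the second factor of~\eqref{eikw} vanishes, and $s_2\ne0$. With $k=g\,s_1/s_2$, its imaginary and real parts give
\[
(t_1^2+k^2-\mu^2s_1^2)\sin2\beta=2\,\mu\,(s_1t_1\cos2\beta+s_2t_2)\,,\qquad t_1^2\cos2\beta+t_2^2\le g^2+k^2+\mu^2\,.
\]
Note that $t_1^2+k^2\ge2\,|g|\,\mu'/|s_2|$, and that $\mu=o(|t_1|)$ as $\delta\to0$ by~\eqref{slope}.

If $\beta_0>0$, the two relations imply $t_1^2+k^2\le C\mu$. Hence $\mu'\le C\mu$, which contradicts~\eqref{slope}.

If $\beta_0=0$, the second relation gives $t_1^2+t_2^2\le(1+o(1))\,g^2/s_2^2$. The first one and the Cauchy-Schwarz inequality then give $\mu'\le(\frac12+o(1))\,\mu/\beta$. This contradicts~\eqref{slope} as well.

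Thus $M\equiv0$. By complex conjugation, the same argument applies to negative $\beta$. The points with small imaginary $w_1$ are covered by the mean value inequality in $w_1$.

\step{Step 3: the normal derivative of $h$ vanishes.} Let $v=\Im w_2$. By Step~2, $h\le C\,|v|$ near the real unit circle. Let $w^0\in\Sigma$ lie in this region, and suppose that $\limsup_{w\to w^0}h/|v|>c>0$, say on the side $v>0$. For $\Phi=v\,(c+n\,|w-w^0|^2+n^2v^2)$, the function $h-\Phi$ has a positive local maximum at a point where $v>0$ and $n\,|w-w^0|^2+n^2v^2\le C$. Letting $n\to\infty$, we obtain~\eqref{eikw} at $w^0$ with $\xi=(0,-it)$ and $t\ge c$. This forces $(w_1^0)^2$ to be real.

So $h/|v|\to0$ at all points of $\Sigma$ in this region where $w_1^2\notin\R$. By the mean value inequality in $w_1$ and dominated convergence, the same holds at the remaining points. By compactness, $\bar h=o(s)$.
\end{proof}

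\begin{lem}\label{Lem:tame}
For $u\in\mathcal X_R$, there are constants $C$ and $L$ such that $|u|\le C\,|r|^{-3/2}\,e^{L|\theta|}$ for real $\varphi$ and $|r|\le R/4$.
\end{lem}
\begin{proof}
\step{Bounded $\theta$.} Assume that $r^{3/2}u$ is bounded for $(\theta,\epsilon)=(\theta_0,0)$ and $|r|\le R/2$. Let $s$ be as above, and take $\delta<1/20$ such that $h=0$ for $s\le3\delta$. We claim that $r^{3/2}u$ is bounded for $s\le\delta/2$ and $|r|\le R/2$.

Suppose that it is not. On $\{s\le3\delta,\,|r|\le R/2\}$, let
\[
\Lambda(s)=\frac\varepsilon{|r|}+\frac n{(\delta-s)_++n^2\,|r|}\,,\qquad\Phi=-\frac32\log|r|+\int_{-\delta}^s\Lambda(s')\,ds'\,.
\]
Since $\log^+|u|=o(1/|r|)$, the function $\log|u|-\Phi$ attains its maximum. Where $s=0$, $s\ge2\delta$ or $|r|\ge n^{-2}$, it is at most a constant $C_n$ independent of $\varepsilon$. On the other hand, its maximum tends to $+\infty$ as $\varepsilon\to0$. Choose $\varepsilon<1/n$ such that the maximum exceeds $C_n+n$. Let $\mathsf z_n$ be a maximum point and $\Lambda_n$ the value of $\Lambda$ there.

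As $n\to\infty$, we have $r_n\to0$, $\Lambda_n\to\infty$ and $r_n\Lambda_n\to0$. Because $|\partial_s\Lambda|\le\Lambda^2/n$, we have $\Lambda=(1+o(1))\,\Lambda_n$ within distance $O(1/\Lambda_n)$ of $\mathsf z_n$. Thus $u(\mathsf z_n+\eta/\Lambda_n)/|u(\mathsf z_n)|$ is locally bounded, and its limits are nonzero entire functions. It follows that $s_n\Lambda_n\to\infty$, since a limit would otherwise vanish on a translate of $\R^2$.

Hence $\Phi$ is asymptotically linear at the scale $1/\Lambda_n$. Along a subsequence, Lemma~\ref{Lem:exp} applies with $m=0$ and $\xi=(\xi_0,0)-i\,e$, where $e$ is a real unit vector and $|\xi_0|\le4\delta$. It gives $\xi^2=0$, which is false. This proves the claim.

By Lemma~\ref{Lem:ind}, one value of $\delta$ works for all $\theta_0$ in a compact interval. Together with Cauchy's estimates, the claim shows that $|r|^{3/2}(|u|+|\nabla_{\tau,\varphi}u|)$ is bounded for $|\theta|\le2\pi$, $\epsilon=0$ and $|r|\le R/2$.

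\step{Large $\theta$.} This applies to every element of $\mathcal X_{R/2}$. By the closed graph theorem, the resulting bound for $|r|\le R/4$ is at most a constant times the norm in $\mathcal X_{R/2}$. The functions $u_k=u(\cdot+2\pi ik,\cdot)$ solve~\eqref{sys}. Using Lemma~\ref{Lem:ext} for $R/4\le|r|\le R/2$, we get
\[
\|u_{k\pm1}\|_{\mathcal X_{R/2}}\le C\,\|u_k\|_{\mathcal X_{R/2}}+C\,e^{C|k|}\,,
\]
and the lemma follows by induction.
\end{proof}

\subsection{Divergence of the Frobenius series}

\begin{proof}[Proof of Theorem~\ref{Thm:rigid}]
Let $R_1=R/4$. The Mellin transform $\hat u(\zeta)=\int_0^{R_1}r^{-\zeta-1}u\,dr$ takes values in $L^2(S^2)$ and is holomorphic for $\Re\zeta<-3/2$. By Lemma~\ref{Lem:tame}, for $|\Im\zeta|\ge L+1$ we can deform the path of integration into a vertical half-line starting at $\tau=\log R_1$. This continues $\hat u$ to all such $\zeta$, with
\begin{equation}\label{off}
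\|\hat u(\zeta)\|\le C\,R_1^{-\Re\zeta}\quad\mbox{for}\quad|\Im\zeta|\ge L+1\,.
\end{equation}

\step{The poles.} Expand $V=\sum_{k\ge0}V_k$, where $V_k$ is a homogeneous polynomial of degree $k$ in $x$ and $|V_k|\le2|\nu|\,r^k$ for $|y|=1$. The first equation of~\eqref{sys} gives
\begin{equation}\label{diff}
D(\zeta)\,\hat u(\zeta)=-S(\zeta)\,\hat u(\zeta-1)-\sum_{k\ge0}V_k\,\hat u(\zeta-1-k)+R_1^{-\zeta}\,u_\partial\,,
\end{equation}
where $u_\partial$ is a boundary term independent of $\zeta$ and $S(\zeta)$ comes from $\bb\cdot P$. By~\eqref{P}, $S(\zeta)$ changes the relative angular momentum $j$ by at most one and has norm $O(1+j+|\zeta|)$. The factor $V_k$ changes $j$ by at most $k$.

Iterating~\eqref{diff} continues each component $\hat u_j$ meromorphically to $\C$. By~\eqref{Dinv}, the possible poles are the points $\gamma_\ell-1+k$ with integers $k\ge0$. They are pairwise distinct by~\eqref{qj}. So each of them occurs at most once in any term of the iteration, and all poles are simple. For $j$ and $|\zeta|$ of size $O(n)$, the iteration has $O(n)$ steps. It bounds $\hat u_j(\zeta)$ by $n^{Cn}$, apart from the factors $|\zeta-\zeta'|^{-1}$ coming from possible poles $\zeta'$ within distance one.

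Suppose first that no $\hat u_j$ has a pole. By~\eqref{qj}, there is a periodic family of vertical lines at positive distance from all possible poles. The preceding bound on these lines, \eqref{off} and the Phragm\'en-Lindel\"of principle show that $R_1^\zeta\,\hat u_j(\zeta)$ is bounded on $\C$. It tends to zero as $\zeta\to-\infty$. Hence $u=0$ for $r<R_1$, as desired.

Otherwise, let $\zeta_0$ be the leftmost pole. By~\eqref{diff}, $\zeta_0=\gamma_\ell-1$ for some $\ell$, and the residue has relative angular momentum $\ell$. Let $\psi_n(x,y)$ be $r^{\zeta_0+n}$ times the residue at $\zeta_0+n$, extended to all $y\neq0$ by homogeneity and rotations. Then $\psi_0\ne0$ and, with $\psi_n=0$ for $n<0$,
\begin{equation}\label{Frob}
(\ba\cdot p+W)\,\psi_n=-\bb\cdot P\,\psi_{n-1}-\sum_{k\ge0}V_k\,\psi_{n-1-k}\,.
\end{equation}
Thus $\psi_n$ has relative angular momenta at most $\ell+n$. Let $\psi_n^{\rm top}$ be its component with $j=\ell+n$. We shall derive incompatible upper and lower bounds on it.

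\step{Upper bound.} Fix $b>1$. For large $n$, consider the rectangle $|\Re\zeta-\zeta_0-n|\le b$, $|\Im\zeta|\le L+1$. Let $\pi_n$ be the monic polynomial whose zeros are the possible poles within distance $b+1$ of $\zeta_0+n$. Its degree is $O(bn)$.

The holomorphic function $\pi_n\,\hat u_{\ell+n}$ is bounded by $C_b^n\,n^{Cn}$ in the rectangle, with $C$ independent of $b$. By~\eqref{off}, it is bounded by $C_b^n$ on the horizontal sides. The harmonic measure of the vertical sides at the centre tends to zero as $b\to\infty$. Finally $|\pi_n'(\zeta_0+n)|\ge c_b^n$ with $c_b>0$, because $q_\ell$ is isolated modulo one among the $q_j$. For a suitable $b$, the two-constants theorem gives
\begin{equation}\label{upper}
\|\psi_n^{\rm top}(\cdot,y)\|_{L^2(S^2)}\le C^n\,n^{n/4}\quad\mbox{for}\quad|y|=1\,.
\end{equation}

\step{The recursion.} We now work with one component in $\C^N$ for which $\psi_0\neq0$. The terms $V_k$ in~\eqref{Frob} do not contribute to $\psi_n^{\rm top}$. The kernel of $D_\ell(\zeta_0)$ is one copy of the representation of spin $\ell$. So $\psi_0(\cdot,y)$ is parametrized by a harmonic polynomial $Y_0(\cdot,y)$ of degree $\ell$.

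Spin $j+1$ occurs exactly once in the product of spin $1$ and spin $j$. By rotation covariance, $\psi_n^{\rm top}$ therefore depends only on the harmonic part $Y_n$ of $(x\cdot\nabla_y)^nY_0$. The dependence can be computed on highest weight vectors. That is, we take $\eta\in\C^3$ with $\eta\cdot\eta=0$, put $Z=\eta\cdot x$, and replace $Y_n$ by $Z^{\ell+n}$ and $\nabla_y$ by $\eta$.

Let $q=q_\ell$ and $j=\ell+n$. For even $n$, the top component has the form
\[
\phi=U_n\,r^qZ^j\,,\qquad E=r^{q-1}Z^{j-1}\big(A_n\,Z\,x+B_n\,r^2\,\eta+C_n\,r\,x\wedge\eta\big)\,,
\]
with $C_n=0$ in Case~I and $U_n=0$ in Case~II. The next one is
\[
\frac{A_n}g\,r^qZ^j\,(0,\,x\wedge\eta)\quad\mbox{in Case I},\qquad-\frac{A_n}g\,r^qZ^{j+1}\,(1,0)\quad\mbox{in Case II}.
\]
Indeed, with $A_{-2}=0$, substitution in~\eqref{Frob} leaves in Case~I
\[
gA_n=q\,U_n\,,\qquad gB_n-j\,U_n=A_{n-2}/g\,,\qquad(q+j+2)\,A_n+(q+1)\,B_n+g\,U_n=0\,,
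\]
and in Case~II
\[
gA_n=-q\,C_n\,,\qquad gB_n-(q+j+1)\,C_n=-A_{n-2}/g\,,\qquad-jA_n+(q+1)\,B_n+g\,C_n=0\,.
\]
Since $q\ne0$ and $\psi_0\neq0$, we have $A_0\ne0$. Elimination, together with $(q+j+1)^2-\gamma_j^2=(2q+1)\,n$, gives in both cases
\[
A_n=-\,\frac{q\,(q+1)}{g^2\,(2q+1)\,n}\,A_{n-2}\,,\qquad n=2,4,\dots
\]
As $q\notin\{0,-\frac12,-1\}$, we obtain $\|\psi_n^{\rm top}\|\ge c^n\,n^{-n/2}\,\|Y_n\|$ in $L^2(S^2)$ for all $n\ge1$. Comparing with~\eqref{upper}, we find for every null vector $\eta$ and every $y\ne0$ that
\[
|(\eta\cdot\nabla_y)^n\,Y_0(\eta,y)|=|Y_n(\eta,y)|\le C^n\,n^{3n/4}\,.
\]

\step{Conclusion.} The function $t\mapsto Y_0(\eta,y+t\eta)$ is therefore entire. Since the total angular momentum is fixed, $Y_0$ is a finite sum of polynomials multiplied by complex powers of $y\cdot y$. So this entire function has polynomial growth, of an order independent of $\eta$ and $y$. Hence $(\eta\cdot\nabla_y)^nY_0(\eta,y)=0$ for some fixed $n$.

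A harmonic polynomial of degree $\ell$ is determined by its values on any $2\ell+1$ distinct null directions $\eta_i$. Thus $\prod_i(\eta_i\cdot\nabla_y)^n$ annihilates $Y_0$. Take three disjoint sets of such directions. The three symbols have no common zero in $\C^3\setminus\{0\}$, because a plane contains at most two null directions. By the Nullstellensatz, all $y$-derivatives of $Y_0$ of some high order vanish, so $Y_0$ is a polynomial in $y$.

But $Y_0$ is homogeneous in $y$ of degree $d-\zeta_0$, whose real part is negative because $\zeta_0>-1/2$. Hence $Y_0=0$, which contradicts $\psi_0\ne0$.
\end{proof}

\section{The Hardy inequality at the triple collision}\label{Sec:Hardy}

Let $|\nu|\le\sqrt3/2$. All functions in this section have a fixed total angular momentum. We write $z=\sigma+it$, and denote by $H_z$ and $\tT_z$ the actions of $H$ and $\tT$ on functions of degree $-\frac52-z$, restricted to $\Sp$. Thus
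\[
H_z=H_0+i\,z\,\Gamma\,,\qquad\Gamma=\ba\cdot x+\bb\cdot y\,,\qquad\|\Gamma\|\le1\,.
\]
Let $\Dom=\{u\in L^2(\Sp):H_0u\in L^2(\Sp)\}$. Apply Lemma~\ref{Lem:local} to the product of $u\in\Dom$ with a cutoff in $\rho$, and integrate in $\rho$. This shows that the smooth functions vanishing near the three collision sets are dense in $\Dom$. In particular $H_0$ is symmetric on $\Dom$, and it is enough to prove estimates for such functions.

We identify covectors of $\Sp$ with pairs $(p,P)$ satisfying $A:=x\cdot p+y\cdot P=0$, and put $J=x\wedge p+y\wedge P$. If $A=J=0$, the four vectors are coplanar, and
\begin{equation}\label{char}
|x|\,|p|=|y|\,|P|\,,\qquad|x|^2\,p\cdot P=-|P|^2\,x\cdot y\,.
\end{equation}
By~\eqref{alg}, $H_z$ and the angular momentum therefore form an elliptic system away from $\mathcal K$.

We equip $\Sp\setminus\{x=0\}$ with the metric $r^{-2}dx^2+dy^2$. It has bounded geometry, with a cylindrical end at $r=0$. The symbol
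\[
\lambda=\big(1+\rho^2\,|P|^2+|J|^2\big)^{1/2}
\]
is comparable to one plus the length of the covector. A \emph{weight} is a positive function $w(\lambda)$ such that $|(\lambda\partial_\lambda)^kw|\le C_k\,w$. We denote by $\|u\|_{[w]}$ the corresponding Sobolev norm, based on the surface measure of $\Sp$, and write $\|u\|_s$ when $w=\lambda^s$.

We use the symbolic calculus and the sharp G\aa rding inequality for systems, see \cite[Sections~18.5 and~18.6]{Hor}. The latter says that a nonnegative Hermitian symbol of weight $w^2$ defines an operator bounded below by $-C\,\|u\|^2_{[w\lambda^{-1/2}]}$. These tools are applied in unit balls of the metric, with uniform constants. In such a ball $r$ varies by a bounded factor. With
\[
\omega:=W/\lambda\,,
\]
the function $\langle\omega\rangle=(1+\omega^2)^{1/2}$ is therefore equivalent to a weight there, again uniformly.

Fix rotation invariant cutoffs $\chi$ and $\tilde\chi$ on $\Sp$ which vanish near $X_1=0$ and $X_2=0$. We take $\chi=1$ near $\mathcal K$, which contains $\{x=0\}$, and $\tilde\chi=1$ near the support of $\chi$.

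\begin{lem}\label{Lem:ellip}
For $u\in\Dom$, any bounded weight $w$, and $z$ in a compact set,
\begin{align}
\|W\tilde\chi u\|_{[w/\lambda]}&\le C\,\big(\|\tilde\chi u\|_{[w]}+\|\tilde\chi H_0u\|_{[w]}\big)\,,\label{Wu}\\
\|(1-\chi)\,u\|_{1/2}+\|Wu\|_{-2}&\le C\,\big(\|H_zu\|+\|u\|_{-1}\big)\,.\label{comp}
\end{align}
\end{lem}
\begin{proof}
Only small $r$ matters in~\eqref{Wu}. There we replace $\Sp$ by $\{|y|=1\}$ and write $(\ba\cdot p+W)u=Hu-(\bb\cdot P+V)u$. The operator $\bb\cdot P+V$ has order one for our metric. The multiplier $D(\zeta)^{-1}$ is bounded on $\Re\zeta=-\frac12$ and preserves the radial and angular frequencies. This gives~\eqref{Wu}, and with it the bound on the second term of~\eqref{comp}.

By ellipticity, the first term needs attention only near a nucleus, say near $X_1=0$. Let $v$ be the homogeneous extension of $u$, smoothly cut off to $|X_1|\le\varepsilon$ and $1\le|X_2|\le2$. Dilations and rotations express $\nabla_{X_2}v$ in terms of $X_1\cdot\nabla_{X_1}v$ and $X_1\wedge\nabla_{X_1}v$. Up to terms of order zero,
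\[
\|\nabla_{X_2}v\|\le C\,\big\||X_1|\,\boldsymbol\sigma^{(1)}\cdot\nabla_{X_1}v\big\|\le C\,\varepsilon\,\|\nabla_{X_2}v\|+C\,\|Hv\|\,.
\]
For small $\varepsilon$, this controls $\nabla_{X_2}v$, and hence the one-electron operator applied to $v$. It therefore controls $v$ in $H^{1/2}$. The terms of order zero are absorbed by interpolation and by the elliptic estimate in the surrounding region.
\end{proof}

\begin{lem}\label{Lem:comm}
There is $\delta\in(0,1/4)$ with the following property. Let $F(\lambda)$ be one of the functions
\[
1\,,\qquad F_0:=2-\lambda^{-\delta}\,,\qquad F_{m,\varepsilon}:=\Big(\frac\lambda{1+\varepsilon\lambda}\Big)^{2m}\quad(m>0\,,\;0<\varepsilon<1)\,.
\]
There is an operator $B_F$ of weight $F$, linear in $F$ and affine in $\bar z$, such that for $\sigma\ge0$ and $u\in\Dom$,
\begin{multline}\label{comm}
c\,\min\{\sigma,1\}\,\|\chi u\|^2_{[\sqrt F]}+c\,\|\chi u\|^2_{[\sqrt{\lambda F'}]}\\
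\le\Im\langle B_Fu,H_zu\rangle+C\,\langle z\rangle^C\big(\|\tilde\chi u\|^2_{[w]}+\|\tilde\chi H_zu\|^2_{[w]}\big)\,,
\end{multline}
where $w=\lambda^{-\delta}\sqrt F$. The constants $c>0$ and $C$ do not depend on $z$ or $\varepsilon$.
\end{lem}
\begin{proof}
\step{The multiplier.} Let
\[
\mathsf e^2=|p|^2+|P|^2+\frac{1+|J|^2}{r^2}\,,\qquad f=\exp\Big(-\frac{(x\cdot y)^2}{2\,r^2\rho^2}\Big)\,,\qquad\mathsf q=\chi^2\rho^{2\sigma}F(\lambda)\,f\;\frac{x\cdot P+y\cdot p}{\rho\;\mathsf e^2}\,.
\]
On $\Sp$, $r\,\mathsf e$ is comparable to $\lambda$, so $\mathsf q$ is a symbol of size $rF/\lambda$. Let $Q$ be a symmetric quantization of $\mathsf q$ on $\Sp$, with kernel supported in $\operatorname{supp}\chi$ and near the diagonal. We set $B_F=\tT_{z+1}^*\,Q$.

By~\eqref{alg}, $\tT H=p\cdot P+\tT\,(W+V)$. Hence $2\Im\langle B_Fu,H_zu\rangle$ is the quadratic form of an operator with symbol
\[
\mathsf c=\{p\cdot P,\mathsf q\}+\{W,\mathsf q\,\tT\}+W\,\{\tT,\mathsf q\}\,,
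\]
up to a remainder of size $\langle z\rangle^2\,\langle\omega\rangle\,F/\lambda$. Here $\{a,\cdot\}$ is the Hamiltonian vector field of $a$ on $T^*\R^6$, and the result is restricted to $\rho=1$ and $A=0$. The factor $\rho^{2\sigma}$ in $\mathsf q$ accounts for the degree of $u$. The way $\mathsf q$ is extended to $A\ne0$ changes $\mathsf c$ only by a multiple of $p\cdot P+W\tT$, which will not matter. The symbol $\mathsf c$ has size $\langle\sigma\rangle\langle\omega\rangle F$. By~\eqref{Wu}, the remainder is bounded by the last term of~\eqref{comm}.

\step{The constraints.} Consider the column of symbols
\[
\mathsf k=\Big(\langle\omega\rangle\,\frac J\lambda\,,\quad\langle\omega\rangle\,\frac{r\,T}\lambda\,,\quad\frac{r\,(p\cdot P+W\tT)}{\lambda^2}\Big)\,.
\]
Their action on $u$ is given by the fixed angular momentum, by $H_zu$ and by $\tT_{z+1}H_zu$. Where $\tilde\chi=1$, it is the sum of an operator of size $\langle z\rangle^2\langle\omega\rangle/\lambda$ applied to $u$ and an operator of size $\langle z\rangle/\lambda$ applied to $H_zu$.

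Let $v$ be a unit spinor. By~\eqref{alg}, $|\mathsf k\,v|\ge c\,|\omega|$ if $|\omega|$ exceeds some $\omega_0$. For $|\omega|\le\omega_0$, the variables
\[
r\,,\quad\hat x\,,\quad y\,,\quad rp/\lambda\,,\quad P/\lambda\,,\quad1/\lambda\,,\quad\omega\,,\quad v
\]
range over a bounded semialgebraic set, on which $r\,\omega=g/\lambda$. On its closure, $\mathsf c/(\langle\sigma\rangle F)$ is a bounded linear combination of three fixed Lipschitz functions. Let $\mathcal Z$ be the subset of the closure where $1/\lambda=0$ and $\mathsf k\,v=0$. We claim that on $\mathcal Z$
\begin{equation}\label{pos}
\langle v,\mathsf c\,v\rangle\ge f\,\Big(\tfrac34\,F\cos^2\vartheta+(2\,\sigma F+\lambda F')\sin^2\vartheta\Big)\,,\qquad\sin\vartheta:=\frac{x\cdot P+y\cdot p}{\mathsf e}\,.
\end{equation}

\step{Proof of~\eqref{pos}.} On $\mathcal Z$ we have $r\,\omega=0$. The terms $1+|J|^2$ in $\lambda$ and $\mathsf e$ do not contribute, as they vanish to second order.

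Suppose that $\omega=0$. Then $p\cdot P=0$, so $\hat x\cdot y=0$ by~\eqref{char}. Hence $f=\chi=1$ and $df=d\chi=0$. The symbol $\mathsf c$ is the derivative of $\rho^{2\sigma}F\,\dot\rho$ along a straight line of unit speed. As $\dot\rho=\dot\lambda/\lambda=\sin\vartheta$ and $\ddot\rho=\cos^2\vartheta$, we get~\eqref{pos}.

Suppose that $\omega\ne0$, so that $r=0$. To leading order $\mathsf e=|p|$. The constraints give
\[
\ba\cdot p\,v=0\,,\qquad\bb\cdot p\,v=\pm|p|\,v\,,\qquad p\cdot P\pm W|p|=0\,.
\]
Thus $v$ is an eigenvector of both $\boldsymbol\sigma^{(k)}\cdot p$, and $\langle v,\bb\,v\rangle=\pm\hat p$. It follows that $\langle v,\mathsf c\,v\rangle$ is the derivative of $|p|\,\mathsf q=\rho^{2\sigma}Ff\sin\vartheta$ along
\[
\dot y=\hat p\,,\qquad\dot x=\frac{P\pm W\hat p}{|p|}\,,\qquad\dot p=\pm\frac{W\,x}{r^2}\,,\qquad\dot P=0\,.
\]
In the common plane of the four vectors, use the moving frame in which $\hat y=(0,1)$. Write $\hat x=(\cos\varphi,\sin\varphi)$ and $\hat p=(\cos\vartheta,\sin\vartheta)$. From $A=J=0$ we get
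\[
P=r\,|p|\,\big(\sin(\vartheta-\varphi),\,-\cos(\vartheta-\varphi)\big)\,,\qquad\pm W=r\,|p|\sin\varphi\,.
\]
The angular velocities of $\hat y$, $\hat x$ and $\hat p$ are then $-\cos\vartheta$, $-\cos\varphi\cos(\vartheta-\varphi)$ and $-\sin\varphi\sin(\vartheta-\varphi)$. Therefore
\[
\dot\varphi=-\sin\varphi\,\sin(\vartheta-\varphi)\,,\qquad\dot\vartheta=\dot\varphi+\cos\vartheta\,,\qquad\dot\rho=\dot\lambda/\lambda=\sin\vartheta\,.
\]
Here $f=\exp(-\frac12\sin^2\varphi)$. With $a=1+\sin^2\varphi\in[1,2]$ and $b=\sin\vartheta\sin\varphi\cos\varphi$,
\[
\frac1f\,\frac d{dt}(f\sin\vartheta)=a\cos^2\vartheta-a\,b\cos\vartheta+b^2\ge a\Big(1-\frac a4\Big)\cos^2\vartheta\ge\frac34\cos^2\vartheta\,.
\]
This proves~\eqref{pos}.

\step{Conclusion.} By \L ojasiewicz's inequality, the distance to $\mathcal Z$ is at most $C\,(|\mathsf k\,v|+1/\lambda)^{8\delta}$ for some $\delta\in(0,1/8]$. Distinguish the cases $|\mathsf k\,v|\le\lambda^{-1/4}$ and $|\mathsf k\,v|>\lambda^{-1/4}$, the second of which includes large $|\omega|$. On the support of $\chi$, we obtain the matrix inequality
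\[
\mathsf c-c\,\chi^2\big(\min\{\sigma,1\}\,F+\lambda F'\big)+C\,\langle\sigma\rangle\,F\,\big(\lambda^{-2\delta}+\lambda^{1/2}\,\mathsf k^*\mathsf k\big)\ge0\,.
\]
We multiply the last term by a cutoff between $\chi$ and $\tilde\chi$, and apply the sharp G\aa rding inequality. The symbol has size $\langle\sigma\rangle\langle\omega\rangle^2\lambda^{1/2}F$, so the error has size $\langle\sigma\rangle\langle\omega\rangle^2\lambda^{-1/2}F$. By the description of the action of $\mathsf k$ on $u$, and by~\eqref{Wu}, this error and the added terms are bounded by the last term of~\eqref{comm}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Hardy}]
Let $I(u)=\Im\langle B_{F_0}u,H_zu\rangle$. We prove the stronger estimate
\begin{equation}\label{Mourre}
\sigma\,\|u\|^2+\|u\|^2_{-\delta/2}\le C\,I(u)+C'\,\|H_zu\|^2\qquad\forall\,z\in K\,,\;u\in\Dom\,.
\end{equation}
It implies the proposition because $B_{F_0}$ is bounded. By~\eqref{comp} and~\eqref{comm},
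\begin{equation}\label{Mourre0}
c\,\big(\sigma\,\|u\|^2+\|u\|^2_{-\delta/2}\big)\le I(u)+C\,\|u\|^2_{-\delta}+C\,\|H_zu\|^2\,.
\end{equation}
It thus suffices to find $n$ such that $\|u\|_{-\delta}^2\le n\,I(u)+n^2\,\|H_zu\|^2$.

If there is no such $n$, we can find $z_n\in K$ and $u_n$ with
\[
\|u_n\|_{-\delta}=1\,,\qquad n\,I(u_n)+n^2\,\|H_{z_n}u_n\|^2<1\,.
\]
The lower bound on $I$ contained in~\eqref{Mourre0} shows that $\|H_{z_n}u_n\|\to0$. Also $I(u_n)\le1/n$, so $\|u_n\|_{-\delta/2}$ is bounded. The bound~\eqref{comp} on $Wu_n$ prevents escape to $r=0$. Along a subsequence, $z_n\to z$ and $u_n\to u\ne0$ in the norm $\|\cdot\|_{-\delta}$. We have $H_zu=0$ away from the collision sets, and $(1-\chi)\,u\in L^2$.

For fixed $m$ and $\varepsilon$, $F=F_{m,\varepsilon}$ is a positive multiple of $F_0$ plus a symbol of order $-\delta$. Hence $\limsup\Im\langle B_Fu_n,H_{z_n}u_n\rangle\le0$. In~\eqref{comm}, let $n\to\infty$ and then $\varepsilon\to0$. We obtain
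\[
\|\chi u\|_m\le C_m\,\|\tilde\chi u\|_{m-\delta}\qquad\forall\,m>0\,.
\]
By ellipticity, $u$ is real analytic in the two connected regions $0<|X_1|<|X_2|$ and $0<|X_2|<|X_1|$. Induction, starting at $m=\delta/2$, therefore shows that all norms $\|\chi u\|_m$ are finite.

By Sobolev's embedding in unit balls, the homogeneous extension of $u$ satisfies the assumptions of Theorem~\ref{Thm:rigid}. So it vanishes near $x=0$, and by analyticity in both regions. Thus $u=0$, a contradiction.
\end{proof}

\section{The two-electron Dirac-Coulomb operator}\label{Sec:sa}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Let $|\nu|\le\sqrt3/2$. For $\kappa=0$ the operator is a tensor sum of essentially self-adjoint operators, so we assume that $0<|\kappa|<\sqrt3$.

Suppose that $H^*\Psi=\pm i\,\Psi$ with $\Psi\ne0$. We may take $\Psi$ of fixed total angular momentum. Let $\psi$ be the product of $\Psi$ with a radial cutoff, equal to one near the origin and supported in $\rho<1$. Then $f:=H\psi=\pm i\,\psi+f'$, where $f'$ vanishes near the origin. By Lemma~\ref{Lem:local}, $\Psi-\psi$ belongs to the domain of the closure of $H$, so
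\begin{equation}\label{flux}
\Im\langle\psi,f\rangle=\pm\|\Psi\|^2\ne0\,.
\end{equation}
We shall prove that $\langle\psi,f\rangle$ is real.

\step{Continuation of the Mellin transform.} On $\Sp$, let
\[
\psi_z=\int_0^1\rho^{z+3/2}\,\psi(\rho\,\cdot)\,d\rho\,,\qquad f_z=\int_0^1\rho^{z+5/2}\,f(\rho\,\cdot)\,d\rho\,.
\]
These are holomorphic for $\sigma>\frac12$ and $\sigma>-\frac12$ respectively, $f_z$ is bounded for $\sigma\ge0$, and $H_z\psi_z=f_z$.

By Proposition~\ref{Prop:Hardy}, $H_z:\Dom\to L^2$ has a holomorphic left inverse $G_z$ near each point of $\{\sigma>0\}$. The identity $H_zG_zf_z=f_z$ propagates by analytic continuation, and $H_z$ is injective. Hence $\psi_z$ extends holomorphically to $\sigma>0$, with $H_z\psi_z=f_z$ and
\begin{equation}\label{oneover}
\|\psi_z\|\le C/\sigma\quad\mbox{for bounded }z\,.
\end{equation}
Consequently $f_z=\pm i\,\psi_{z+1}+f'_z$ extends to $\sigma>-1$.

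\step{A bound at infinity.} We claim that
\begin{equation}\label{order}
\log\|\psi_z\|\le C\,\big(\langle z\rangle/\sigma\big)^C\quad\mbox{for}\quad0<\sigma\le2\,.
\end{equation}
For large $N$, let $\mathbb D_N$ be the closed disc with diameter $[1/N,N]$. Put $\|\mathcal Eu\|^2=\|u\|_{-\delta}^2+\|(1-\chi)u\|^2$. For $z\in\mathbb D_N$, the case $F=1$ of~\eqref{comm} gives
\[
\frac cN\,\|u\|^2\le\Im\langle B_1u,H_zu\rangle+N^C\big(\|\mathcal Eu\|^2+\|H_zu\|_{-\delta}^2\big)\,.
\]
Define $R_z:L^2\to\Dom$, holomorphic in $z$, by
\[
\langle v,R_z\phi\rangle_\Dom=-i\,\langle B_1v,\phi\rangle+2\,N^C\langle H_0v,\phi\rangle_{-\delta}+c\,N^{-3}\langle H_0v,\phi\rangle\,.
\]
In both of the last two scalar products, $2\Re\langle H_0u,H_zu\rangle=\|H_0u\|^2+\|H_zu\|^2-|z|^2\|\Gamma u\|^2$. Therefore
\[
\Re\langle u,R_zH_zu\rangle_\Dom\ge c'\,N^{-3}\,\|u\|_\Dom^2-N^{C'}\|\mathcal Eu\|^2\,.
\]

The singular values of $\mathcal E$ on $\Dom$ decay like a power. Indeed, interpolation in~\eqref{comp} shows that the region $r<\varepsilon$ contributes $O(\varepsilon^{\delta/2})$ in norm. The rest is covered by $O(|\log\varepsilon|)$ unit balls, in which we gain $\delta$ derivatives. So there are a constant $a$ and an orthogonal projection $\Pi$ in $\Dom$, of rank at most $N^a$, such that
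\[
L_z=R_zH_z+N^a\,\Pi\quad\mbox{satisfies}\quad\Re L_z\ge\tfrac12\,c'N^{-3}\quad\mbox{on }\mathbb D_N\,.
\]
Let $G$ be a left inverse of $H_1$. Inserting $\psi_z=G\,(f_z+i(1-z)\,\Gamma\psi_z)$ in the term $\Pi\psi_z$, we get
\[
(1+K_z)\,\psi_z=L_z^{-1}(R_z+N^a\,\Pi\,G)\,f_z\,,\qquad K_z=i\,(z-1)\,N^aL_z^{-1}\,\Pi\,G\,\Gamma\,.
\]

The function $\mathsf d(z)=\det(1+K_z)$ is holomorphic, with $\mathsf d(1)=1$. Both $|\mathsf d(z)|$ and $\|\mathsf d(z)(1+K_z)^{-1}\|$ are bounded by the exponential of the trace norm of $K_z$. With a new constant $C$, we thus have $\log|\mathsf d|\le N^C$ and $\log\|\psi_z\|\le N^C-\log|\mathsf d(z)|$ on $\mathbb D_N$.

The subharmonic function $\log\|\psi_z\|$ is then at most the Poisson integral of the nonnegative function $N^C-\log|\mathsf d|$. At $z=1$ this integral is at most $N^C$. By Harnack's inequality, it is at most a power of $N$ on $\mathbb D_{N/2}$. Choosing $N=C\langle z\rangle^2/\sigma$ proves~\eqref{order}.

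\step{The line $\sigma=0$.} Let $0\le\eta\in C_c^\infty(\R)$. We claim that
\begin{equation}\label{thr}
\lim_{\sigma\to0_+}\sigma\int\eta(t)\,\|\psi_{\sigma+it}\|^2\,dt=0\,.
\end{equation}
Let $v_z$ be holomorphic with values in $L^2(\Sp)$, and bounded by $M$ in a fixed neighbourhood of $i\operatorname{supp}\eta$. By~\eqref{oneover}, $\langle v_z,\psi_z\rangle=\langle v_{-\bar z},\psi_z\rangle+O(M)$. The first term on the right is holomorphic and $O(M/\sigma)$, so it has a second primitive which is $O(M)$. Two integrations by parts give, uniformly for small $\sigma>0$,
\begin{equation}\label{avg}
\Big|\int\eta(t)\,\langle v_z,\psi_z\rangle\,dt\Big|\le C\,M\,.
\end{equation}
Take $v_z=B_{F_0}^*f_z$. Then~\eqref{Mourre} shows that $\int\eta\,\|\psi_z\|^2_{-\delta/2}\,dt$ stays bounded as $\sigma\to0_+$.

Next take $F=\varepsilon F_{1/2,\varepsilon}$ and $v_z=B_F^*f_z$. The operators $B_F^*$ are bounded and tend strongly to zero as $\varepsilon\to0$. So~\eqref{avg} holds with $M=M_\varepsilon\to0$. As $F\le(\varepsilon\lambda)^\delta$, \eqref{comm} gives
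\[
\sigma\int\eta\,\|\chi\psi_z\|^2_{[\sqrt F]}\,dt\le C\,(M_\varepsilon+\varepsilon^\delta)\,.
\]
By~\eqref{comp}, $\|\psi_z\|^2\le C\,\|\chi\psi_z\|^2_{[\sqrt F]}+C_\varepsilon\,(\|\psi_z\|^2_{-\delta/2}+1)$. Letting $\sigma\to0$ and then $\varepsilon\to0$ proves~\eqref{thr}.

\step{The shift of contour.} The function $\Theta(z)=\langle f_{-\bar z},\psi_z\rangle$ is holomorphic for $0<\sigma<1$. Since $H_0$ is symmetric, $\Im\langle\psi_z,f_z\rangle=\sigma\,\langle\psi_z,\Gamma\psi_z\rangle$. For small $\sigma$ and bounded $t$, it follows that
\[
|\Im\Theta(z)|\le\sigma\,\|\psi_z\|^2+C\,\sigma\,\|\psi_z\|\,.
\]
By~\eqref{thr}, $\Im\Theta\to0$ in $L^1_{\rm loc}(dt)$ as $\sigma\to0_+$. By Schwarz reflection, $\Theta$ extends holomorphically to $|\sigma|<1$, with $\Theta(-\bar z)=\overline{\Theta(z)}$.

By~\eqref{order}, $\log|\Theta|\le C\,(\langle t\rangle/|\sigma|)^C$ for $|\sigma|\le3/4$. We use the theorem of Levinson and Sj\"oberg, in the form given by Domar~\cite{Domar}: the subharmonic functions on a rectangle which lie below a given function $M(\sigma)$, with $\int\log^+M\,d\sigma<\infty$, are uniformly bounded above on compact subsets. Applied to $\langle t_0\rangle^{-C}\log|\Theta(\cdot+it_0)|$, it gives $\log|\Theta|\le C\,\langle t\rangle^C$ for $|\sigma|\le1/2$.

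By Plancherel's theorem, $\Theta$ is integrable on the line $\sigma=\frac12$, and $\int\Theta(\frac12+it)\,dt=2\pi\,\langle f,\psi\rangle$. Apply Cauchy's theorem to $e^{-\varepsilon\cos z}\,\Theta(z)$ and let $\varepsilon\to0$. The integral equals the one over $\sigma=-\frac12$, which is its complex conjugate. So $\langle f,\psi\rangle$ is real, in contradiction with~\eqref{flux}. This proves the essential self-adjointness.

\step{Optimality.} If $|\nu|>\sqrt3/2$, the maximal domain of the one-electron operator contains a function, supported near the origin, on which the expectation of that operator is not real. Multiply it by a smooth bump in $X_2$, supported away from the origin. The product lies in the domain of $H_{\nu,\kappa}^*$, and the remaining terms have real expectations on it. So $H_{\nu,\kappa}^*$ is not symmetric.

If $|\kappa|>\sqrt3$, we use the channel $j=0$ of $\ba\cdot p+W$ in Case~I. For $\phi=\phi_1(r)/r$ and $E=\phi_2(r)\,\hat x/r$, it acts as
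\[
\begin{pmatrix}g/r&\partial_r+1/r\\-\partial_r+1/r&g/r\end{pmatrix}.
\]
This is the lowest radial channel of a one-electron operator with coupling $|g|>\sqrt3/2$. We conclude in the same way, with a bump in $y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:mol}]
As in Lemma~\ref{Lem:local}, it is enough to approximate an element of the maximal domain which is supported in a small ball. In such a ball, the operator differs by a bounded potential either from a translate of some $H_{\nu,\kappa}$ with $|\nu|\le\sqrt3/2$, or from a tensor sum of two one-electron operators. Both are essentially self-adjoint. Multiplying their approximating sequences by a cutoff gives the result.
\end{proof}

\end{document}
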